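\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Div}{\mathcal{D}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\newtheorem{question}{Question}

\title[Bilateral shifts, inner functions and synthesis]{Weighted bilateral shifts, singular inner functions and spectral synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
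We determine all translation invariant subspaces of the weighted space $\ell^2_\omega(\Z)$ for regular non-quasianalytic weights which equal $1$ for $n\geq 0$ and grow at least like $\exp(c\sqrt{|n|})$ as $n\to-\infty$. These are the hyperinvariant subspaces of the corresponding weighted bilateral shift. They are parametrized by an open subset of the unit circle together with a locally finite singular measure on it, and each is an intersection of subspaces generated by singular inner functions. This yields a Tauberian theorem, and a corresponding classification on the real line. We also show that a function with this kind of one-sided spectral decay splits into clumps, each of which has the same decay.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Some background}
Let $\T$ be the boundary of the unit disk $\D$, and let $f_n$ denote the Fourier coefficients of a function $f$ on $\T$. Given an increasing concave function $p$ with $p(0)=0$, we consider the Hilbert space $X=X_p$ of those $f\in L^2(\T)$ for which
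\[
\|f\|^2:=\sum_{n\in\Z}|f_n|^2\omega_n^2<\infty,\qquad
\omega_n:=\begin{cases}1,&n\geq0,\\ e^{p(|n|)},&n<0.\end{cases}
\]
Multiplication by $z$ on $X$ is an invertible weighted bilateral shift. A closed subspace $M$ is \emph{bi-invariant} if $zM=M$. On the Fourier side these are the translation invariant subspaces of $\ell^2_\omega(\Z)$, and they coincide with the hyperinvariant subspaces of the shift (see \cite{Sh}). We write $[f]$ for the smallest one containing $f$.

For $p=0$, Wiener's theorem identifies the bi-invariant subspaces with the measurable subsets of $\T$. For unbounded $p$ there are two classical sources of examples. If $\sum p(n)/n^2<\infty$, one may prescribe the support of the functions, as in Wermer's work \cite{We}. Esterle \cite{Es} discovered that proper subspaces are also generated by suitable singular inner functions
\begin{equation}\label{inner}
S_\sigma(z)=\exp\Big(-\int_\T\frac{\zeta+z}{\zeta-z}\,d\sigma(\zeta)\Big),
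\end{equation}
where $\sigma$ is a finite positive singular measure. For sufficiently regular \emph{quasianalytic} weights, where $\sum p(n)/n^2=\infty$, the second source accounts for everything. This follows from the work of Esterle and Volberg \cite{EV}; see also Domar \cite{Do97}. It rests on Volberg's theorem \cite{Vo}, by which $\log|f|$ is then integrable for every non-zero $f\in X$. To our knowledge, no complete description has been available for any unbounded non-quasianalytic weight of the above form.

Our starting point is a local substitute for Volberg's theorem found by Malman \cite{Ma}. He proved that if $f_n=\mathcal O(\exp(-c\sqrt{|n|}))$ on a half-line, then $f$ lives on an open set on which $\log|f|$ is locally integrable. We will show that, for regular weights between this threshold and Volberg's, the two classical sources combine to produce all bi-invariant subspaces.

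\subsection{The lattice of bi-invariant subspaces}

\begin{defn}{\textbf{(Regular weights)}}\label{regular}
A continuous increasing function $p\not\equiv0$ on $[0,\infty)$ with $p(0)=0$ is \emph{regular} if
\begin{enumerate}[(i)]
\item $p$ is concave,
\item $t\mapsto p(t^2)$ is convex,
\item $\sum_{n\geq1}p(n)/n^2<\infty$.
\end{enumerate}
Its \emph{critical mass} is $\kappa:=\lim_{\xi\to\infty}p(\xi)^2/(8\xi)\in(0,\infty]$.
\end{defn}

From now on, $p$ is regular. It is enough that (i) and (ii) hold for large arguments, since a bounded modification of $p$ does not change $X$. Examples are
\[
c\,\xi^\alpha\quad(1/2\leq\alpha<1),\qquad c\sqrt\xi\,(\log\xi)^s\quad(s>0),\qquad c\,\xi/(\log\xi)^s\quad(s>1).
\]
We have $\kappa=c^2/8$ for $p(\xi)=c\sqrt\xi$, and $\kappa=\infty$ in the other examples.

The Beurling algebra $\B=\{\chi:\sum|\chi_n|\omega_n<\infty\}$ acts on $X$ by multiplication, and the bi-invariant subspaces are the closed $\B$-submodules. By (iii), $\B$ contains partitions of unity subordinate to any open cover of $\T$ (see \cite{Do56}).

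\begin{defn}{\textbf{(Divisors)}}
A \emph{divisor} is a pair $(U,\nu)$, where $U\subset\T$ is open and $\nu$ is a positive singular measure on $U$, finite on compact subsets of $U$, all of whose point masses are smaller than $\kappa$. We let $X(U,\nu)$ be the closed linear span in $X$ of the functions
\begin{equation}\label{generators}
\chi S_{\nu|K},
\end{equation}
where $K\subset U$ is a closed arc and $\chi\in\B$ is supported in the interior of $K$.
\end{defn}

The zero measure is allowed, and nothing is required of $\nu$ near the boundary of $U$.

\begin{mainthm}\label{A}
The map $(U,\nu)\mapsto X(U,\nu)$ is a bijection from the set of divisors onto the set of all bi-invariant subspaces of $X$. We have $X(U,\nu)\subset X(U',\nu')$ if and only if $U\subset U'$ and $\nu\geq\nu'$ on $U$.
\end{mainthm}

In particular, all regular weights with $\kappa=\infty$ produce isomorphic lattices.

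\subsection{Membership and completeness of translates}
The divisor of a subspace can be read off from the Fourier coefficients of its elements.

\begin{defn}{\textbf{(Divisibility)}}
A finite positive singular measure $\sigma$ on $\T$, and also the function $S_\sigma$, is \emph{subcritical} if all point masses of $\sigma$ are smaller than $\kappa$. In this case, write $1/S_\sigma(z)=\sum_{k\geq0}s_kz^k$ in $\D$. We say that $S_\sigma$ \emph{divides} $f\in X$ if
\begin{equation}\label{divides}
\sum_{k\geq0}s_kf_{n-k}=\big(f\overline{S_\sigma}\big)_n,\qquad n\in\Z.
\end{equation}
\end{defn}

The series converges absolutely, as we shall see. The condition says that formal division of the Fourier series by $S_\sigma$ agrees with pointwise division on $\T$.

\begin{mainthm}\label{B}
If $\sigma$ is subcritical, then $[S_\sigma]$ consists of the functions in $X$ which $S_\sigma$ divides. For every divisor,
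\[
X(U,\nu)=\bigcap\big\{[S_\sigma]:\sigma\text{ is subcritical and }\sigma\leq\nu\text{ on }U\big\}.
\]
Thus $g\in[f]$ if and only if every subcritical $S_\sigma$ dividing $f$ also divides $g$. In particular, $[f]=X$ if and only if no non-constant subcritical $S_\sigma$ divides $f$.
\end{mainthm}

\begin{example}
Let $p(\xi)=c\sqrt\xi$ and let $\delta_1$ be the unit mass at $1$. The subspaces $[S_{a\delta_1}]$ decrease strictly for $0\leq a\leq c^2/8$. For $a\geq c^2/8$ they all equal $X(\T\setminus\{1\},0)$, which is the closure of the functions vanishing near $1$. This follows from the two theorems and Lemma \ref{lattice}(v) below.
\end{example}

\subsection{Clumps}
The next theorem describes how a function is related to its open set.

\begin{mainthm}\label{C}
Let $f\in X$ and $[f]=X(U,\nu)$. Then $f=0$ almost everywhere outside $U$, and $\log|f|$ is locally integrable on $U$. For every component $I$ of $U$ we have $1_If\in[f]$. The series $\sum_I1_If$ converges to $f$ in $X$, and
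\[
C^{-1}\|f\|^2\leq\sum_I\|1_If\|^2\leq C\|f\|^2,
\]
where $C$ depends only on $p$.
\end{mainthm}

The existence of an open set with the first two properties is Malman's theorem. The new point is that the discontinuous cutoffs $1_I$ cause no loss in the spectral decay.

\subsection{The real line}
Put $\omega(\xi)=1$ for $\xi\geq0$ and $\omega(\xi)=e^{p(|\xi|)}$ for $\xi<0$. Divisors on $\R$ are defined as on $\T$. We identify intervals of length less than $1$ with arcs by $x\mapsto e^{ix}$. For such intervals $K$, the functions \eqref{generators} become functions on $\R$ supported in $K$.

\begin{mainthm}\label{D}
The closed translation invariant subspaces of $L^2(\R,\omega^2d\xi)$ correspond bijectively to the divisors $(U,\nu)$ on $\R$. The subspace belonging to $(U,\nu)$ is the closed linear span of the Fourier transforms of the functions \eqref{generators}.
\end{mainthm}

\subsection{Additional comments and a question}
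\subsubsection{The range of weights}
If $p(\xi)=\xi^\alpha$ with $\alpha<1/2$, then $X$ contains non-zero functions supported on nowhere dense closed sets, by results of Khrushchev \cite{Kh} (see the discussion in \cite{Ma}). So Theorem \ref{A} fails below the exponent $1/2$. At the other end, condition (iii) is needed for the cutoffs in \eqref{generators} to exist. Condition (ii), however, is a regularity assumption which is stronger than the lower bound used in \cite{Ma}. We need it in Lemmas \ref{radial} and \ref{local}.

\begin{question}
Does Theorem \ref{A} hold, with $\kappa=\infty$, if (ii) is replaced by $p(\xi)/\sqrt\xi\to\infty$?
\end{question}

\subsubsection{Relation to earlier methods}
The extensions of Section \ref{sec2} go back to Dyn'kin \cite{Dy}. Their use together with the Carleman transform follows Borichev and Hedenmalm \cite{BH} and Esterle and Volberg \cite{EV}. The device of making such an extension holomorphic where it is not too small is Volberg's \cite{Vo}. Lemma \ref{boot} develops Malman's approximation of $1/S_\sigma$ by outer functions from \cite{Ma}. The link between local operators and entire functions of zero exponential type, used in Lemma \ref{local}, is classical \cite{dB}. The main new step is the synthesis theorem of Section \ref{sec5}.

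\subsection{Outline of the rest of the article}
Section \ref{sec2} sets up extensions and duality, and Section \ref{sec3} treats divisibility. There we attach to each $f$ a closed set of \emph{flat points}. Section \ref{sec4} describes the functionals annihilating $[f]$ away from this set, and Section \ref{sec5} shows that the set itself contributes nothing further. The main theorems are deduced in Section \ref{sec6}.

\subsection{Some notation}
We write $m$ for normalized arc length on $\T$ and $dA$ for planar Lebesgue measure. For $z\in\D$ we always put $y=y(z)=\log(1/|z|)$. The Poisson kernel at $z$ is then at most $\coth(y/2)\leq2/y+1$. A function $G$ on $\D$ has \emph{bounded means} if $\sup_{r<1}\int_\T|G(r\zeta)|\,dm(\zeta)<\infty$. Constants $C$ may change from line to line and may depend on the functions under consideration. An estimate containing $C_\delta$ holds for every $\delta>0$. Standard facts on the Hardy, Nevanlinna and Smirnov classes can be found in \cite{Ga}.

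\section{Extensions and duality}\label{sec2}

\subsection{Convexity lemmas}
Define the Legendre envelope
\[
\lambda(y)=\sup_{\xi\geq0}\big(p(\xi)-y\xi\big),\quad y>0,\qquad\lambda(\infty)=0.
\]
It is continuous and non-increasing. The function $p(t^2)$ is the supremum of its supporting lines $\sqrt{8a}\,t-b$, so $\lambda(y)$ is the supremum of the corresponding functions $2a/y-b$. Thus $\lambda$ is a convex function of $1/y$, and
\begin{equation}\label{kappa}
y\lambda(y)\uparrow2\kappa\quad\text{as }y\downarrow0.
\end{equation}
Moreover, for every $y_0>0$ there are finite numbers $a\leq\kappa$ and $b\geq0$ such that
\begin{equation}\label{tangent}
2a/y-b\leq\lambda(y)\quad\text{for all }y,\text{ with equality at }y=y_0.
\end{equation}
Since $p(k)/k$ decreases, summing $p(k)/k^2$ over $\sqrt n\leq k\leq n$ shows that $p(n)\log n=o(n)$. Consequently, for positive integers $n$,
\begin{equation}\label{small}
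ny\leq2p(n)+2\quad\Longrightarrow\quad n\leq C_\delta e^{\delta/y}.
\end{equation}

The next lemma is a version of a construction of Clunie and K\"ovari \cite{CK}.

\begin{lem}\label{CK}
Let $\phi$ be continuous and convex on $[0,\infty)$. There are consecutive intervals $[t_j,t_{j+1}]$ covering $[0,\infty)$, the last one possibly unbounded, and affine functions $L_j\leq\phi$, such that $L_j\geq\phi-1$ on $[t_j,t_{j+1}]$ and $\sum_je^{2L_j}\leq Ce^{2\phi}$.
\end{lem}

\begin{proof}
Put $t_0=0$. Given $t_j$, let $L_j$ be the affine function of largest slope such that $L_j(t_j)=\phi(t_j)-1$ and $L_j\leq\phi$ on $[t_j,\infty)$. Let $t_{j+1}=\sup\{t:L_j(t)\geq\phi(t)-1\}$, and stop if this is infinite. By convexity, $\phi-L_j$ is at most $1$ on $[t_j,t_{j+1}]$ and at least $1$ elsewhere. If $t_{j+1}<\infty$, it vanishes at a point of this interval.

The affine function $L_j-L_{j+1}$ vanishes at $t_{j+1}$. It is at least $1$ where $L_j$ touches $\phi$, and at most $-1$ where $L_{j+1}$ does. Hence it is at least $1$ to the left of $t_j$, and at most $-1$ to the right of $t_{j+2}$. It follows that $L_j\leq\phi+1-|j-k|$ on $[t_k,t_{k+1}]$, which gives the bound on the sum. It also follows that the slope increases by at least $1/(t_{j+1}-t_j)$ in each step, so the points $t_j$ have no finite limit.
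\end{proof}

\subsection{The Carleman transform}
The algebra $\B$ is dense in $X$, so $X^*\subset\B^*$. We write a functional $\Phi\in\B^*$ as $\ip g\Phi=\sum_ng_n\Phi_{-n-1}$, and identify it with its \emph{Carleman transform}
\[
\Phi(w)=\ip{(z-w)^{-1}}{\Phi}=\begin{cases}\sum_{k\geq0}\Phi_kw^k,&|w|<1,\\-\sum_{k<0}\Phi_kw^k,&|w|>1.\end{cases}
\]
For $g\in\B$ and $\Phi\in\B^*$, and also for $g\in X$ and $\Phi\in X^*$, Abel summation gives
\begin{equation}\label{abel}
\ip g\Phi=\lim_{r\to1^-}\frac1{2\pi i}\int_\T g(\zeta)\big(\Phi(r\zeta)-\Phi(\zeta/r)\big)\,d\zeta.
\end{equation}

The \emph{support} of $\Phi$ is the smallest closed set $Z\subset\T$ such that $\Phi$ annihilates all $\chi\in\B$ vanishing near $Z$. Its complement is the largest open set across which the two halves of the Carleman transform continue each other analytically. One inclusion in this classical fact follows from \eqref{abel}. The other holds because $z$ has spectrum $Z$ in the quotient of $\B$ by the closure of the functions vanishing near $Z$.

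Let $\Phi\in X^*$. Outside $\D$ it is of class $H^2$, and we denote its exterior boundary function by $\Phi_e$. Also $\sum_{k\geq0}|\Phi_k|^2e^{-2p(k)}<\infty$. We split the sum $\sum e^{p(k)-ky}$ according to whether $ky\leq2p(k)$, and use \eqref{small}, to obtain
\begin{equation}\label{growth}
|\Phi(z)|\leq C_\delta e^{\lambda(y)+\delta/y},\qquad z\in\D.
\end{equation}

For $f\in X$ and $\Phi\in X^*$, define the product $f\cdot\Phi\in\B^*$ by $\ip\chi{f\cdot\Phi}=\ip{\chi f}\Phi$. Then $\Phi$ annihilates $[f]$ exactly when $f\cdot\Phi=0$. The support of $f\cdot\Phi$ lies in $\supp f\cap\supp\Phi$. If $\chi\in\B$, then $\chi\cdot\Phi\in X^*$.

\subsection{Asymptotically holomorphic extensions}
Write $f_+(z)=\sum_{n\geq0}f_nz^n$.

\begin{lem}\label{ext}
Every $f\in X$ is the boundary function of a function $F$ on $\D$ such that $F-f_+\in C^1(\overline\D)$,
\begin{equation}\label{dbar}
|\dbar F(z)|\leq C_\delta e^{-\lambda(y)+\delta/y},
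\end{equation}
and
\begin{equation}\label{L1}
\int_\D|\Phi\,\dbar F|\,dA\leq C\Big(\sum_{k\geq0}|\Phi_k|^2e^{-2p(k)}\Big)^{1/2},\qquad\Phi\in X^*.
\end{equation}
If $f\in H^2$, then $F=f_+$.
\end{lem}

\begin{proof}
Apply Lemma \ref{CK} to $-p$ and write $-L_j(\xi)=c_j+y_j\xi$. As $p$ is unbounded and $p(\xi)=o(\xi)$, we have $y_j>0$ and all the intervals are bounded. Also $c_j\geq\lambda(y_j)$. Discard the intervals $(t_j,t_{j+1}]$ containing no integer, let $N_j$ be the largest integer in each remaining one, and put
\[
f^j(z)=\sum_{t_j<n\leq t_{j+1}}f_{-n}z^{-n},\qquad F=f_++\sum_j\psi_j(y)f^j.
\]
Here $\psi_j$ is smooth, decreases from $1$ to $0$ on $[y_j,y_j+1/N_j]$, is constant on either side, and satisfies $|\psi_j'|\leq2N_j$.

Suppose that $y\leq y_j+1/N_j$. For $n\in(t_j,t_{j+1}]$ we then have $ny\leq p(n)+2-c_j$. So on the circle $|z|=e^{-y}$, the quadratic mean of $f^j$ is at most $Ce^{-c_j}\|f^j\|$, and its maximum is at most $CN_j^{1/2}e^{-c_j}$. Moreover, $N_j\leq C_\delta e^{\delta/y}$ by \eqref{small}. Taking $y=y_j$, we see that $y_j\to0$, and from \eqref{kappa} that $e^{-c_j}\leq CN_j^{-4}$. The $N_j$ are distinct integers, so the series converges in $C^1(\overline\D)$.

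Only indices with $y_j\leq y\leq y_j+1/N_j$ contribute to $\dbar F(z)$. Each contributes at most $CN_j^{3/2}e^{-\lambda(y)}$, and satisfies $N_j\leq C_\delta e^{\delta/y}$. This proves \eqref{dbar}. Finally, two applications of the Cauchy--Schwarz inequality give
\[
\int_\D|\Phi\,\dbar F|\,dA\leq C\sum_j\|f^j\|\Big(\sum_{k\geq0}|\Phi_k|^2e^{2L_j(k)}\Big)^{1/2}\leq C\|f\|\Big(\sum_{k\geq0}|\Phi_k|^2\sum_je^{2L_j(k)}\Big)^{1/2},
\]
and \eqref{L1} follows.
\end{proof}

The letter $F$ will always denote this extension of $f$. We will often use the following standard observation.

\begin{lem}\label{pomp}
If $G\in C^1(\D)$ and $|\dbar G|\leq M$, then $G=H+k$, where $H$ is analytic, $k$ is continuous on $\overline\D$ and $|k|\leq2M$. If $G$ also has bounded means, then $H\in H^1$, so $G$ has a boundary function $g$, and
\[
\int_\T|G(r\zeta)|\,dm(\zeta)\leq\|g\|_1+4M,\qquad|G(z)|\leq C\,\frac{\|g\|_1+M}{1-|z|}
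\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
Take $k(w)=-\frac1\pi\int_\D\dbar G(z)(z-w)^{-1}dA(z)$, and apply the usual $H^1$ estimates to $H=G-k$.
\end{proof}

\subsection{A formula for the product}

\begin{lem}\label{product}
Let $f\in X$, $\Phi\in X^*$ and $\Psi=f\cdot\Phi$. Then $\Psi=F\Phi+R$ in $\D$ and $\Psi=R$ outside $\overline\D$, where
\[
R(w)=\frac1\pi\int_\D\frac{\Phi\,\dbar F}{z-w}\,dA(z)-\frac1{2\pi i}\int_\T\frac{f\Phi_e}{\zeta-w}\,d\zeta.
\]
The function $R$ has the following properties:
\begin{enumerate}[(i)]
\item the integrals $\int_\T|R(r\zeta)|^{1/2}dm(\zeta)$ are bounded for $r\neq1$,
\item $|R(z)|\leq C_\delta e^{\delta/y}$ in $\D$,
\item $R(r\zeta)-R(\zeta/r)\to-f\Phi_e$ in measure as $r\to1^-$.
\end{enumerate}
\end{lem}

\begin{proof}
Use \eqref{abel} with $g=f/(z-w)$, and apply the Cauchy--Pompeiu formula to $F(z)\Phi(rz)$. By \eqref{L1}, we may let $r\to1$ in the area integral. This gives the formula.

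The function $R$ is the Cauchy transform of a finite measure whose density in $\D$ is locally bounded. Sweep the parts of the measure on the two sides of the circle $|w|=r$ onto that circle. This does not change their transforms on the opposite side. Kolmogorov's theorem then bounds the $L^{1/2}$-quasinorm of $R$ on the circle by a constant times the total variation, for $1/2\leq r\leq2$. The other radii cause no difficulty, so (i) holds.

For (ii), split the integral at distance $(1-|w|)/2$ from $w$. Use \eqref{growth} and \eqref{dbar} on the near part, and the total variation on the rest.

In (iii), the line integral contributes $-f\Phi_e$. The area integral contributes zero if its density has compact support in $\D$, and hence in general, by the bound used for (i).
\end{proof}

\section{Division by singular inner functions}\label{sec3}

Let $\sigma$ be subcritical. There is $a<\kappa$ such that all sufficiently short arcs have mass at most $a$. Hence
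\begin{equation}\label{sub}
1/|S_\sigma(z)|\leq Ce^{2a/y},\qquad z\in\D.
\end{equation}
By \eqref{kappa} and \eqref{dbar}, the function $\dbar(F/S_\sigma)$ is bounded. Cauchy's estimates give $|s_k|\leq C\exp\sqrt{8ak}$, so $\sum|s_k|^2e^{-2p(k)}<\infty$. In particular, the series in \eqref{divides} converges absolutely.

Formula \eqref{inner} defines $S_\sigma$ also outside $\overline\D$, where $1/S_\sigma(\zeta/r)=\overline{S_\sigma(r\zeta)}$. Therefore
\[
\Phi_\sigma:=1/S_\sigma-e^{-\sigma(\T)}
\]
belongs to $X^*$, and its support lies in $\supp\sigma$. By \eqref{abel}, the difference between the two sides of \eqref{divides} equals $\ip{z^{-n-1}f}{\Phi_\sigma}$. So $S_\sigma$ divides $f$ if and only if $f\cdot\Phi_\sigma=0$. In particular, the functions divisible by $S_\sigma$ form a bi-invariant subspace.

We will use the following consequence of inner-outer factorization. If $H$ is analytic in $\D$, and the non-zero function $h\in H^\infty$ has no common inner factor with $S_\sigma$, then
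\begin{equation}\label{coprime}
S_\sigma H\in H^1\ \text{ and }\ hH\in H^{1/2}\quad\Longrightarrow\quad H\in H^1.
\end{equation}
A non-zero function of Nevanlinna class can be written as $h/(h_0S_\tau)$, where $h,h_0\in H^\infty$, $h_0$ is outer, and $h$ has no common inner factor with $S_\tau$. We call $\tau$ its \emph{polar measure}.

\begin{lem}\label{division}
Let $f\in X$ and $\Phi\in X^*$, and let $\sigma$ be subcritical.
\begin{enumerate}[(i)]
\item If $f\cdot\Phi=0$, and $\Phi|\D$ is of Nevanlinna class with polar measure $\tau\geq\sigma$, then $F/S_\sigma$ has bounded means.
\item If $F/S_\sigma$ has bounded means, $S_\sigma\Phi|\D\in H^2$, and the interior boundary function of $\Phi$ equals $\Phi_e$, then $f\cdot\Phi=0$.
\item $S_\sigma$ divides $f$ if and only if $F/S_\sigma$ has bounded means.
\end{enumerate}
\end{lem}

\begin{proof}
Write $F/S_\sigma=H+k$ as in Lemma \ref{pomp}.

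(i) We have $S_\sigma H=F-S_\sigma k\in H^1$. Write $\Phi=h/(h_0S_\tau)$. Since $F\Phi=-R$, we get $|hH|\leq|h_0R|+C$, so $hH\in H^{1/2}$. Now apply \eqref{coprime}.

(ii) Here $H\in H^1$ has boundary values in $L^2$, so $H\in H^2$. The restrictions of $F\Phi=(H+k)S_\sigma\Phi$ to the circles $|z|=r$ therefore converge to $f\Phi_e$ in $L^1$. Apply the Cauchy--Pompeiu formula to $F\Phi$ on $|z|<r$ and let $r\to1$. This gives $R=-F\Phi$ in $\D$ and $R=0$ outside $\overline\D$.

(iii) This is trivial for $\sigma=0$. Otherwise $\Phi_\sigma=(1-e^{-\sigma(\T)}S_\sigma)/S_\sigma$ has polar measure $\sigma$, and its two boundary functions agree. So (i) and (ii) apply to it.
\end{proof}

Let $\Div(f)$ be the set of subcritical $\sigma$ such that $S_\sigma$ divides $f$.

\begin{lem}\label{lattice}
Let $f\in X$ and let $\sigma$ be subcritical. Each of the conditions (i)--(iv) implies that $\sigma\in\Div(f)$:
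\begin{enumerate}[(i)]
\item $\sigma\leq\sigma_1$ for some $\sigma_1\in\Div(f)$,
\item $\sigma$ is the least upper bound of $\sigma_1,\sigma_2\in\Div(f)$,
\item $\sigma$ is the weak-star limit of a sequence $\sigma_k\in\Div(f)$,
\item $f$ vanishes near $\supp\sigma$.
\end{enumerate}
Furthermore,
\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item for any finite positive singular measure $\tau$, we have $\sigma\in\Div(S_\tau)$ if and only if $\sigma\leq\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i) and (v) are immediate from Lemma \ref{division}(iii). In (iv), the support of $f\cdot\Phi_\sigma$ is empty. In (ii), write $F/S_\sigma=H+k$. Then $S_{\sigma-\sigma_1}H$ and $S_{\sigma-\sigma_2}H$ lie in $H^1$. The two measures here are mutually singular, so \eqref{coprime} applies. In (iii), the estimate \eqref{sub} holds for $\sigma_k$ uniformly for large $k$. By Lemma \ref{pomp}, the means of $F/S_{\sigma_k}$ are then uniformly bounded, and we let $k\to\infty$.
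\end{proof}

\begin{defn}{\textbf{(Flat points)}}
A point $\zeta\in\T$ is \emph{flat} for $f$ if $a\delta_\zeta\in\Div(f)$ whenever $0\leq a<\kappa$. The set of flat points is denoted by $E_f$.
\end{defn}

The set $E_f$ is closed, by Lemma \ref{lattice}(iii). If $\zeta\in E_f$ and $0<a<\kappa$, then Lemma \ref{pomp} gives $|F(r\zeta)|\leq C|S_{a\delta_\zeta}(r\zeta)|/(1-r)\to0$ as $r\to1$. Therefore
\begin{equation}\label{vanish}
f=0\quad\text{almost everywhere on }E_f.
\end{equation}

\section{Annihilating functionals away from the flat points}\label{sec4}

\subsection{A criterion for flatness}
The next lemma says that a point is flat if $\log(1/|F|)$ accumulates an infinite mass there.

\begin{lem}\label{boot}
Let $f\in X$, and let $r_k\in(1/2,1]$ tend to $1$. Let $u_k\geq0$ be bounded functions on $\T$, supported on arcs shrinking to $\zeta_0$, with $m_k:=\int u_k\,dm\to\infty$. Let $V_k$ be the Poisson integral in $|z|<r_k$ of the boundary function $r_k\zeta\mapsto u_k(\zeta)/m_k$. Assume that, for all $k$,
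\[
\int_\T\big(|F(r_k\zeta)|e^{u_k(\zeta)}\big)^{1/2}dm(\zeta)\leq C_1,\qquad V_k(z)\leq C_1(\lambda(y)+1).
\]
Then $\zeta_0\in E_f$.
\end{lem}

\begin{proof}
Write $S^t$ for $S_{t\delta_{\zeta_0}}$. Let $a$ be the supremum of those $t<\kappa$ for which $S^t$ divides $f$, and suppose that $a<\kappa$. Then $S^a$ divides $f$. Choose $\eta>0$ so small that $a+\eta<\kappa$ and $2\kappa(1-C_1\eta)>2a+\eta$. Put $\epsilon_k=\eta/m_k$. Let $h_k$ be analytic in $|z|<r_k$ with $|h_k|=e^{\eta V_k}$ and $h_k(0)>0$, and set
\[
G_k=Fh_k/S^{(1-\epsilon_k)a}.
\]
Each $G_k$ has bounded means in its disk. By \eqref{dbar} with $\delta=\eta$, and by \eqref{kappa}, the functions $\dbar G_k$ are uniformly bounded. On the circle $|z|=r_k$ we have
\[
|G_k|=|F/S^a|^{1-\epsilon_k}\big(|F|e^{u_k}\big)^{\epsilon_k}.
\]
The quadratic means of $F/S^a$ are bounded, as in the proof of Lemma \ref{division}(ii). By H\"older's inequality, the boundary functions of $G_k$ are uniformly bounded in $L^1$ once $\epsilon_k\leq1/3$. Lemma \ref{pomp} now bounds all the means of $G_k$ uniformly. But $G_k\to F/S^{a+\eta}$ locally uniformly in $\D$. So $S^{a+\eta}$ divides $f$, a contradiction.
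\end{proof}

\begin{lem}\label{logint}
The function $\log|f|$ is locally integrable on $\T\setminus E_f$.
\end{lem}

\begin{proof}
Suppose that it is integrable on no open arc containing $\zeta_0$. Let $I_k$ be such arcs shrinking to $\zeta_0$. Put $r_k=1$ and $u_k=1_{I_k}\min(\log^+(1/|f|),N_k)$, with $N_k$ so large that $m_k\geq k$. Then $|f|e^{u_k}\leq|f|+1$ and $V_k\leq2/y+1$. By \eqref{kappa} and Lemma \ref{boot}, we have $\zeta_0\in E_f$.
\end{proof}

\subsection{The structure of annihilating functionals}

\begin{prop}\label{nev}
Let $f\in X$ and $\Phi\in X^*$. If $f\cdot\Phi=0$ and $\supp\Phi\cap E_f=\varnothing$, then $\Phi|\D$ is of Nevanlinna class, and its boundary function equals $\Phi_e$.
\end{prop}

\begin{proof}
We first choose suitable radii. By \eqref{kappa}, there are $y_*,K>0$ such that $1/\lambda(y)\leq Ky/2$ on $(0,y_*]$. For large $k$, let $y_k$ maximize $1/\lambda(y)-Ky$ on $[1/k,y_*]$. Then $-K/k\leq-Ky_k/2$, so $y_k\to0$. For $y_k<y\leq y_*$ we have $1/\lambda(y)\leq1/\lambda(y_k)+K(y-y_k)$, and hence
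\begin{equation}\label{sun}
\min\Big(\lambda(y_k),\frac1{K(y-y_k)}\Big)\leq2\lambda(y).
\end{equation}
Put $r_k=e^{-y_k}$ and $u=\log^+|\Phi|$.

Suppose that $\Phi|\D$ is not of Nevanlinna class. Then $\int u(r_k\zeta)\,dm\to\infty$. After normalization, the measures $u(r_k\zeta)\,dm$ have a subsequence converging weak-star to a probability measure. Let $\zeta_0$ be a point of its support. Since $u$ is bounded near each point of $\T\setminus\supp\Phi$, we have $\zeta_0\in\supp\Phi$. Along the subsequence, we may choose arcs $I_k$ shrinking to $\zeta_0$ so slowly that $u_k(\zeta)=1_{I_k}(\zeta)u(r_k\zeta)$ has integral $m_k\to\infty$.

We verify the hypotheses of Lemma \ref{boot}. The first holds because $|F|e^u\leq|F|+|R|$. By \eqref{growth} and \eqref{kappa}, $u_k\leq C\lambda(y_k)$, so for large $k$
\[
V_k(z)\leq\min\Big(C\lambda(y_k),\frac2{y-y_k}+1\Big).
\]
The second hypothesis now follows from \eqref{sun}. Thus $\zeta_0\in E_f$, contrary to assumption.

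So $\Phi|\D$ is of Nevanlinna class, and has a boundary function $\Phi_i$. Lemma \ref{product}(iii) gives $f\Phi_i=f\Phi_e$. By Lemma \ref{logint}, $f\neq0$ almost everywhere on $\supp\Phi$, so $\Phi_i=\Phi_e$ there. On the rest of $\T$ they agree by analyticity.
\end{proof}

\section{Spectral synthesis at the flat points}\label{sec5}

In this section we prove that a product $f\cdot\Phi$ which is supported in $E_f$ must vanish.

\subsection{Finite sets}
On the radius leading to a flat point, $F$ obeys the same estimate as $\dbar F$.

\begin{lem}\label{radial}
If $1\in E_f$, then $|F(z)|\leq C_\delta e^{-\lambda(y)+\delta/y}$ for $z\in[0,1)$.
\end{lem}

\begin{proof}
It suffices to consider small $\delta$ and points $z_0=e^{-y_0}$ with small $y_0$. Choose $a,b$ as in \eqref{tangent}. Since $2a\geq y_0\lambda(y_0)$, the number $a'=a-\delta$ lies in $(0,\kappa)$.

The Langevin function $L(y)=\coth(y/2)-2/y$ is increasing and concave on $[0,\infty)$, with $L(0)=0$. Its tangent at $y_0$ therefore has the form $\alpha+\beta y$ with $\alpha,\beta\geq0$. Put
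\[
q(z)=e^{-b-a'\alpha}z^{\lceil a'\beta\rceil}/S_{a'\delta_1}(z).
\]
Then $|q|\leq1$ almost everywhere on $\T$, and
\[
|q(z)|\leq e^{2a'/y-b}\leq e^{\lambda(y)-2\delta/y},\qquad|q(z_0)|\geq e^{\lambda(y_0)-2\delta/y_0-y_0}.
\]
The function $qF$ has bounded means, because $1\in E_f$. By \eqref{dbar}, $|\dbar(qF)|\leq C_\delta$ independently of $z_0$. Lemma \ref{pomp} gives $|q(z_0)F(z_0)|\leq C_\delta/y_0$, and the claim follows since $\delta$ is arbitrary.
\end{proof}

\begin{prop}\label{finite}
Let $f\in X$ and $\Phi\in X^*$. If the support of $\Psi=f\cdot\Phi$ is a finite subset of $E_f$, then $\Psi=0$.
\end{prop}

\begin{proof}
Replacing $\Phi$ by $\chi\cdot\Phi$ for a cutoff $\chi$, and rotating, we may assume that $1\in E_f$ and that $\Psi$ is analytic on the sphere except at $1$. By Lemma \ref{product}(i), $\Psi$ is of class $H^{1/2}$ outside $\overline\D$. Let $O$ be the outer function in $\D$ with $|O|=(1+|f_+|+|\Psi|)^{-1}$ on $\T$. Let $M\geq1$ bound $|\Psi|$ on $|z-1|\geq1/2$, and put
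\[
v=\log^+(|O\Psi|/M).
\]
This function is subharmonic in $\D$ and continuous on $\overline\D\setminus\{1\}$. It vanishes on $\T\setminus\{1\}$ and for $|z-1|\geq1/2$. The function $G=OF$ is bounded, and
\begin{equation}\label{OPsi}
|O\Psi|\leq|G||\Phi|+|R|\quad\text{in }\D.
\end{equation}

\emph{Step 1: we have $v\leq C/y+C$.} If $\kappa<\infty$, this follows from \eqref{OPsi}, \eqref{growth}, \eqref{kappa} and Lemma \ref{product}(ii). Assume then that $\kappa=\infty$. By \eqref{dbar} and Lemma \ref{radial}, we can choose $C_0>0$ so that, with $\lambda_0=\lambda(y)-1/y-C_0$,
\[
|\dbar G|\leq e^{-\lambda_0}\ \text{ in }\D,\qquad|G|\leq e^{-\lambda_0}\ \text{ on }[0,1).
\]
Let $\Omega=\{z\in\D:|G|>e^{-\lambda_0}\}$. On $\Omega$ we have $|\dbar G/G|\leq1$. The Cauchy transform provides a continuous solution of $\dbar k=1_\Omega\dbar G/G$ with $|k|\leq2$, and $Ge^{-k}$ is analytic in $\Omega$. For $N\geq0$, put
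\[
c(N)=\sup_\D\,(Nv-\lambda_0)\in[C_0,\infty].
\]
We claim that, whenever $c(N)$ is finite,
\begin{equation}\label{slide}
\log|G|+Nv\leq c(N)+C_1\quad\text{in }\D,
\end{equation}
where $C_1$ does not depend on $N$.

To prove this, we rotate $G$ away from the singularity of $v$. For small $t>0$, let $\Sigma=\{z\in\D:t<\arg z<\pi\}$. The function $v$ is bounded on $\Sigma$, so
\[
V(z)=\log\big|(Ge^{-k})(e^{-it}z)\big|+Nv(z)-c(N)
\]
is subharmonic and bounded above on $\Sigma\cap e^{it}\Omega$. Since $\lambda_0$ is radial, $V\leq2$ on $\D\setminus e^{it}\Omega$. This set includes the radius $\arg z=t$. On the rest of $\partial\Sigma$ we have $v=0$, so the upper limits of $V$ there are at most $\log^+\|G\|_\infty+2$. By the maximum principle, this bound holds throughout $\Sigma$. Letting $t\to0$ gives \eqref{slide} in the upper half of $\D$. The lower half is treated symmetrically, and the diameter by continuity.

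We insert \eqref{slide} in \eqref{OPsi}, and use \eqref{growth} and Lemma \ref{product}(ii) with $\delta=1$. Since $c(N)-Nv+\lambda_0\geq0$, we obtain
\begin{equation}\label{iterate}
v\leq\big(c(N)-Nv+\lambda_0\big)+2/y+C_2,
\end{equation}
with $C_2$ independent of $N$. Now $1/y=o(\lambda_0)$ as $y\to0$. So $c(0)$ is finite, and if $c(N)$ is finite, then \eqref{iterate} shows that $(N+\frac12)v-\lambda_0\to-\infty$ as $|z|\to1$. By induction, every $c(N)$ is finite and is attained in $\D$. At a point where it is attained, \eqref{iterate} reads $v\leq2/y+C_2$. Therefore
\[
c(N)\leq NC_2+\sup_y\big(2N/y-\lambda_0\big).
\]
Given $z_0$ with $y_0=y(z_0)$ small, choose $a,b$ as in \eqref{tangent} and take $N=a-\frac12>0$. The last supremum is then attained at $y_0$. Hence $Nv(z_0)\leq\lambda_0(y_0)+c(N)\leq2N/y_0+NC_2$, which completes Step 1.

\emph{Step 2: we have $v=0$.} Regard $v$ as a function of $w=i(1+z)/(1-z)$ in the upper half-plane. It vanishes on $\R$, and by Step 1, $v(\rho e^{i\theta})\leq C\rho/\sin\theta$ for $\rho\geq1$. Poisson's formula in the half-disk of radius $\rho=2|w|$ gives
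\[
v(w)\leq C\int_0^\pi v(\rho e^{i\theta})\sin\theta\,d\theta\leq C|w|,\qquad|w|\geq1.
\]
On the radius $[0,1)$ we have $v\leq\delta/y+C_\delta$, by \eqref{OPsi}, \eqref{growth}, and Lemmas \ref{product}(ii) and \ref{radial}. This means that $v(w)=o(|w|)$ on the imaginary axis. For $\epsilon>0$, the Phragm\'en--Lindel\"of principle shows that $v-\epsilon\operatorname{Im}w$ is bounded above in each of the two quadrants. It is then non-positive in the half-plane. Thus $v=0$.

\emph{Step 3: conclusion.} By Step 2, $O\Psi$ is bounded, so $\Psi|\D$ is of Smirnov class. Its boundary function lies in $L^{1/2}$, so $\Psi$ is of class $H^{1/2}$ on both sides of $\T$. Hence $|\Psi|^{1/2}$ is area integrable near $1$, and the singularity is at most a pole. It follows that $\Psi$ is a polynomial in $1/(z-1)$, so its Laurent coefficients at infinity depend polynomially on their index. These coefficients are $-\ip{z^nf}\Phi$, $n\geq0$. They tend to zero, since $z^nf\to0$ weakly in $X$. Therefore $\Psi=0$.
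\end{proof}

\subsection{A local inner product}
The preceding estimates lose a factor $e^{\delta/y}$, which is harmless at a single point. To treat infinitely many points at once, we use orthogonality instead.

\begin{lem}\label{local}
There is an equivalent inner product on $X$ for which any two functions with disjoint closed supports are orthogonal.
\end{lem}

\begin{proof}
Apply Lemma \ref{CK} to $\phi(t)=p(t^2)$. The resulting functions are $L_j(t)=a_jt-b_j$, where $a_j\geq0$ because $\phi$ increases. Evaluating at $t=0$ shows that $B:=\sum_je^{-2b_j}$ is finite. Define
\[
W(\xi)=1+B+\sum_je^{-2b_j}\cosh\big(2a_j\sqrt\xi\big).
\]
This entire function is comparable to $e^{2p(\xi)}$ for $\xi\geq0$, and lies between $1$ and $1+2B$ for $\xi\leq0$. Thus
\[
(f,g)_W=\sum_{n\in\Z}W(-n)f_n\overline{g_n}
\]
is an equivalent inner product on $X$.

Since $|W(\xi)|\leq W(|\xi|)$, the function $W$ has zero exponential type. For such functions, Wigert's theorem (see \cite{Bi}) states that $\sum_{k\geq0}W(k)z^k$ continues analytically to the sphere minus $\{1\}$, and equals $-\sum_{k<0}W(k)z^k$ for $|z|>1$. So $\sum_kW(k)r^{|k|}\zeta^k\to0$ as $r\to1$, uniformly on compact subsets of $\T\setminus\{1\}$. If $f$ and $g$ have disjoint supports, then $h(\zeta)=\int_\T f(\zeta x)\overline{g(x)}\,dm(x)$ vanishes near $1$, and $h_n=f_n\overline{g_n}$. Hence
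\[
(f,g)_W=\lim_{r\to1^-}\int_\T h(\zeta)\sum_kW(k)r^{|k|}\zeta^k\,dm(\zeta)=0.\qedhere
\]
\end{proof}

\subsection{The synthesis theorem}

\begin{prop}\label{synthesis}
Let $f\in X$, and let $I$ run through the components of $\T\setminus E_f$.
\begin{enumerate}[(i)]
\item The functions $1_If$ belong to $X$, they are pairwise orthogonal for $(\cdot,\cdot)_W$, and their sum converges to $f$ in $X$.
\item If $\Phi\in X^*$ and $\supp(f\cdot\Phi)\subset E_f$, then $(1_If)\cdot\Phi=0$ for every $I$, and $f\cdot\Phi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
If $E_f$ has at most one point, then (i) is trivial and (ii) is Proposition \ref{finite}. We assume that it has at least two.

(i) Fix components $I_1,\dots,I_N$, and let $Z\subset E_f$ be the set of their endpoints. A functional annihilating all elements of $X$ which vanish near $Z$ is supported in $Z$. By Proposition \ref{finite}, it annihilates $f$. So $f$ is the limit in $X$ of functions $g_k$ vanishing near $Z$.

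Any $g\in X$ which vanishes near $Z$ is the sum of the functions $1_{I_j}g$ and a remainder, and these $N+1$ pieces have disjoint closed supports. Each piece is the product of $g$ and a cutoff from $\B$, so it belongs to $X$. By Lemma \ref{local}, the pieces are orthogonal. Applying this to $g_k-g_l$, we see that the pieces of $g_k$ converge in $X$. Hence the functions $1_{I_j}f$ and $f-\sum_j1_{I_j}f$ belong to $X$ and are pairwise orthogonal. By Bessel's inequality, $\sum_I1_If$ converges in $X$. Its sum is $f$, by \eqref{vanish}.

(ii) If $\chi\in\B$ is supported in $I$, then $\chi1_If=\chi f$ is annihilated by $\Phi$. So $(1_If)\cdot\Phi$ is supported at the two endpoints of $I$. By Lemma \ref{lattice}(iv), all points outside $\overline I$ are flat for $1_If$. The set of flat points is closed, so it contains the endpoints as well. Proposition \ref{finite} gives $(1_If)\cdot\Phi=0$. Summing over $I$ gives $f\cdot\Phi=0$.
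\end{proof}

\section{Proofs of the main theorems}\label{sec6}

\subsection{Proof of Theorems \ref{A} and \ref{B}}
For a bi-invariant subspace $M$, put
\[
\Div(M)=\bigcap_{f\in M}\Div(f),\qquad E_M=\bigcap_{f\in M}E_f.
\]
For a divisor, let $\Div(U,\nu)$ be the set of subcritical $\sigma$ with $\sigma\leq\nu$ on $U$.

\emph{Step 1: we have $M=\{g\in X:\Div(M)\subset\Div(g)\}$.} Let $\Div(M)\subset\Div(g)$, and let $\Phi\in X^*$ annihilate $M$. We must show that $\ip g\Phi=0$. Since $E_M\subset E_g$, by Proposition \ref{synthesis} it suffices to prove that $\supp(g\cdot\Phi)\subset E_M$.

Let $\zeta\notin E_M$, and choose $f\in M$ with $\zeta\notin E_f$. Take $\chi\in\B$ equal to $1$ near $\zeta$ and supported in a short closed arc $K$ disjoint from $E_f$. The functional $\Theta=\chi\cdot\Phi$ annihilates $M$ and is supported in $K$. We claim that $g\cdot\Theta=0$, which will show that $\zeta\notin\supp(g\cdot\Phi)$.

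If $\Theta$ vanishes in $\D$, then $\Theta=0$ by analytic continuation. Otherwise, Proposition \ref{nev} shows that $\Theta|\D$ is of Nevanlinna class, with boundary function $\Theta_e\in L^2$. Its polar measure $\tau$ is supported in $K$, since $\Theta$ is analytic across the rest of $\T$. By Lemma \ref{division}(i) and (iii), every subcritical $\sigma\leq\tau$ belongs to $\Div(M)$. A point mass of $\tau$ of size at least $\kappa$ would therefore give a point of $E_f$ in $K$. So $\tau$ is subcritical, and $\tau\in\Div(M)\subset\Div(g)$. The function $S_\tau\Theta$ is of Smirnov class with boundary values in $L^2$, so it lies in $H^2$. Lemma \ref{division}(ii) now proves the claim.

\emph{Step 2: we have $\Div(M)=\Div(U,\nu)$ for some divisor.} Put $U=\T\setminus E_M$. By Lemma \ref{lattice}(ii), the family $\Div(M)$ is directed upwards. So $\nu(B)=\sup\{\sigma(B):\sigma\in\Div(M)\}$ defines a Borel measure on $U$.

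Suppose that $\nu$ is infinite on every neighbourhood of some $\zeta\in U$, and let $0<a<\kappa$. By restricting and scaling down elements of $\Div(M)$, we obtain elements of mass $a$ on arcs shrinking to $\zeta$. Lemma \ref{lattice}(iii) gives $a\delta_\zeta\in\Div(M)$. Thus $\zeta\in E_M$, a contradiction. So $\nu$ is locally finite. Likewise $\nu(\{\zeta\})<\kappa$ for $\zeta\in U$, since otherwise $\zeta\in E_M$.

For compact $K\subset U$, the measure $\nu|K$ is the limit in norm of an increasing sequence in $\Div(M)$. Hence it is singular and belongs to $\Div(M)$. So $(U,\nu)$ is a divisor, and $\Div(M)\subset\Div(U,\nu)$.

Conversely, let $\sigma\in\Div(U,\nu)$. Exhausting $U$ by compact sets shows that $\sigma|U\in\Div(M)$. The measure $\sigma|E_M$ is a weak-star limit of subcritical measures supported on finite subsets of $E_M$, and these lie in $\Div(M)$ by Lemma \ref{lattice}(ii). Thus $\sigma|E_M\in\Div(M)$. Since $\sigma$ is the least upper bound of these two restrictions, $\sigma\in\Div(M)$.

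\emph{Step 3: for every divisor, $\Div(X(U,\nu))=\Div(U,\nu)$.} Let $\sigma\in\Div(U,\nu)$, and let $g=\chi S_{\nu|K}$ be as in \eqref{generators}. By Lemma \ref{lattice}(v), $S_{\sigma|K}$ divides $S_{\nu|K}$, and hence $g$. By Lemma \ref{lattice}(iv), $\sigma|(\T\setminus K)\in\Div(g)$. So $\sigma\in\Div(g)$, and therefore $\sigma\in\Div(X(U,\nu))$.

Conversely, let $\sigma\in\Div(X(U,\nu))$, and let $K_0\subset U$ be a short closed arc. Choose $K$ and $\chi$ as in \eqref{generators}, with $\chi=1$ near $K_0$. Then $S_{\sigma|K_0}$ divides both $\chi S_{\nu|K}$ and $(1-\chi)S_{\nu|K}$. So it divides $S_{\nu|K}$, which means that $\sigma\leq\nu$ on $K_0$. Thus $\sigma\in\Div(U,\nu)$.

\emph{Step 4: conclusion.} By Step 1, a bi-invariant subspace $M$ is determined by $\Div(M)$. By Steps 2 and 3, it equals some $X(U,\nu)$. Furthermore, $X(U,\nu)\subset X(U',\nu')$ if and only if $\Div(U',\nu')\subset\Div(U,\nu)$. Testing with point masses, and with restrictions of $\nu'$ to compact sets, we see that this holds if and only if $U\subset U'$ and $\nu'\leq\nu$ on $U$. In particular the divisor is unique, and Theorem \ref{A} is proved.

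We have $\Div([f])=\Div(f)$ for every $f$. So Step 1 and Lemma \ref{lattice}(i) and (v) show that $[S_\sigma]=\{g:\sigma\in\Div(g)\}$ for subcritical $\sigma$. The remaining assertions of Theorem \ref{B} follow from Steps 1 and 3. \qed

\subsection{Proof of Theorem \ref{C}}
By Step 2 above, $U=\T\setminus E_f$. The first two assertions are \eqref{vanish} and Lemma \ref{logint}. Proposition \ref{synthesis}(i) gives the convergence of the series and the norm estimate. By Proposition \ref{synthesis}(ii), every functional annihilating $[f]$ annihilates $1_If$. So $1_If\in[f]$. \qed

\subsection{Proof of Theorem \ref{D}}
We first note that divisors are local. If $J$ is an open arc, then
\begin{equation}\label{loc}
\text{the elements of }X(U,\nu)\text{ with compact support in }J\text{ have closure }X(U\cap J,\nu).
\end{equation}
Indeed, these elements include the generators of $X(U\cap J,\nu)$. They belong to this space by Theorem \ref{B} and Lemma \ref{lattice}(ii) and (iv), applied to $\sigma|J$ and $\sigma|(\T\setminus J)$.

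Let $Y$ be the space of functions on $\R$ whose Fourier transforms lie in $L^2(\R,\omega^2d\xi)$. We must describe the closed subspaces $N\subset Y$ which are invariant under multiplication by all $e^{itx}$, $t\in\R$. By condition (iii) of Definition \ref{regular}, there are cutoffs and partitions of unity on $\R$ consisting of compactly supported functions $\varphi$ with $|\widehat\varphi(\xi)|\leq Ce^{-2p(|\xi|)}$. Since $\omega(\xi)\leq\omega(\eta)e^{p(|\xi-\eta|)}$, these functions multiply $N$ into itself. If $\varphi(0)=1$, then the functions $\varphi(x/k)f(x)$ lie in $N$ and tend to $f$, for every $f\in N$. Hence $N$ is the closed span of the spaces
\[
N_J=\{f\in N:f\text{ has compact support in }J\},
\]
where $J$ runs through the open intervals of length less than $1$.

For functions supported in a fixed compact subset of $J$, the norms of $X$ and $Y$ are equivalent. To see this, take a cutoff $\varphi$ equal to $1$ on that subset and supported in $J$. Up to constant factors,
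\[
\widehat f(\xi)=\sum_nf_n\widehat\varphi(\xi-n),\qquad f_n=\int_\R\widehat f(\xi)\widehat\varphi(n-\xi)\,d\xi,
\]
and Schur's test applies to both formulas.

The closure of $N_J$ in $X$ is bi-invariant. So it equals $X(U_J,\nu_J)$ for a unique divisor, and $U_J\subset J$ by Lemma \ref{lattice}(iv). An element of this closure with compact support in $J$ lies in $N_J$, as we see by multiplying an approximating sequence by a cutoff. By \eqref{loc}, the divisors $(U_J,\nu_J)$ agree on overlaps, and so they define a divisor $(U,\nu)$ on $\R$. The same use of cutoffs shows that $N$ is the closed span in $Y$ of the corresponding functions \eqref{generators}.

Conversely, let $N$ be the closed span of the functions \eqref{generators} for a given divisor $(U,\nu)$ on $\R$. It is invariant, since $e^{itx}\chi$ belongs to $\B$ whenever $\chi\in\B$ is supported in a short interval. The closure of $N_J$ in $X$ is spanned by the products of the generators with cutoffs supported in $J$. By \eqref{loc}, it equals $X(U\cap J,\nu)$. Thus $N$ determines $(U,\nu)$, and the correspondence is bijective. \qed

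\end{document}
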